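\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}\newcommand{\cX}{\mathcal X}
\newcommand{\dia}[1]{\langle#1\rangle}
\newcommand{\hdeg}{\operatorname{\widehat{\deg}}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}

\title{Points of least degree on the modular curve $X(p)$}
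\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the least degree of a non-cuspidal point on the modular curve $X(p)$ is $p^{2+o(1)}$. Equivalently, a number field over which some elliptic curve has full $p$-torsion has degree $\gg_\epsilon p^{2-\epsilon}$, and the exponent is optimal.

From this we obtain bounds with optimal exponents for the size of mod $p$ Galois images, and for the primes at which a division field can be cyclotomic.
\end{abstract}
\maketitle

\section{Introduction}
Let $C$ be a modular curve over $\Q$, not necessarily geometrically connected. The \textit{degree} of a point of $C(\Qb)$ is the number of its Galois conjugates. We write $d(C)$ for the least degree of a point that is not a cusp.

The degrees in which $C$ has infinitely many points are governed by its gonality \cite{Frey}. Abramovich \cite{Abr} showed that the gonality grows linearly with the index. Derickx and van Hoeij \cite{DvH} computed it for $X_1(N)$, and Najman and Orli\'c \cite{NO} for $X_0(N)$, at small levels. The finitely many points far below the gonality are harder to control. They are the subject of the uniform boundedness theorems of Mazur \cite{Maz} and Merel \cite{Mer}, whose explicit form \cite{Par} is exponential in the degree.

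Hindry and Silverman \cite{HS} asked whether $\#E(K)_{\rm tors}$ is at most essentially linear in $[K:\Q]$, and proved this for integral $j$-invariants. Derickx and Stoll \cite{DS} obtained a linear bound for torsion primes under conjectures on analytic ranks. Very recently Yap \cite{Yap} gave a new proof of Merel's theorem for prime torsion. Also, as reported in \cite[\S1.4]{Tur}, Alp\"oge has announced that non-CM mod $p$ images contain $\SL_2(\F_p)$ for $p\gg[K:\Q]^4$.

Here we study the curve $X(p)$ which parametrises elliptic curves with a basis of their $p$-torsion. The Weil pairing gives $d(X(p))\geq p-1$, and a CM curve over $\Q$ gives $d(X(p))\leq 2p^2$. Even the question whether the first bound is attained for large $p$, studied by Merel and Stein \cite{Mer2,MS}, is not settled by the unconditional results above. We prove that the second bound has the correct exponent.

\begin{thm}\label{main}
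For every $\epsilon>0$ there is a $c_\epsilon>0$ with the following property. If $p$ is prime and $E$ is an elliptic curve over a number field $K$ with $E[p]\subseteq E(K)$, then
$$[K:\Q]\geq c_\epsilon\,p^{2-\epsilon}.$$
Hence $d(X(p))=p^{2+o(1)}$.
\end{thm}

For full $p$-torsion this is the exponent that Hindry and Silverman asked for. It has two immediate consequences, in which the exponents are also optimal.

\begin{thm}\label{image}
The mod $p$ Galois image of any elliptic curve over any number field $K$ has at least $c_\epsilon p^{2-\epsilon}/[K:\Q]$ elements.
\end{thm}

\begin{thm}\label{cyclo}
If $K(E[p])=K(\zeta_p)$, for instance if $E[p]\simeq\Z/p\Z\times\mu_p$, then $p\ll_\epsilon[K:\Q]^{1+\epsilon}$. In particular, for large $p$ no elliptic curve has full $p$-torsion over $\Q(\zeta_p)$.
\end{thm}

Let us describe the method and compare it with earlier ones. Let $D$ be the sum of the conjugates of a point of too small a degree. We prove incompatible lower and upper bounds for the N\'eron--Tate height $\|D\|^2$. The lower bound comes from a determinant of theta functions on a product of two conjugate curves, in the spirit of Masser and W\"ustholz \cite{MW}.

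Like Merel's proof, the upper bound rests on a rank zero theorem, here Kato's. We combine it with heights, as Parent \cite{Par2} did for quadratic points, and use no formal immersion. Roughly, $D$ is killed by the Hecke operators with eigenvalues $L(f,1)$ and $L(f,1)^2$. Putting $I_n=-\dia{T_nD,D}$, this suggests
$$\|D\|^2=\sum_{n>1}\frac{I_n}n=\sum_{n>1}\frac{\tau(n)I_n}n .$$
Mumford's inequality \cite{Mum} makes $I_n$ essentially non-negative, and $\tau(n)\geq2$, so $\|D\|$ should vanish. Unfortunately that inequality is only useful for $n$ up to about $p^2$, and the second series has length $p^4$. We control its tail by an explicit inequality of Vojta type \cite{Voj} for pairs of points of \emph{equal} height. This is the main new tool, and it is proved in Section \ref{sec:V}.

Section \ref{sec:limits} explains why the method stops short of the full question of \cite{HS}.

\section{Notation}
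Throughout, $p$ is a large prime, $G=\GL_2(\F_p)$, $N=p(p^2-1)/2$ and $e_p(z)=e^{2\pi iz/p}$. The divisor, M\"obius and Dedekind functions are $\tau,\mu,\psi$. Both $A\lessapprox B$ and $A=O^*(B)$ mean that $|A|\ll_\epsilon p^\epsilon B$ for all $\epsilon>0$. Indices of Hecke and diamond operators are always prime to $p$.

Let $X=X(p)$, so that $X(\C)=\SL_2(\Z)\backslash(\mathbb H^*\times G)$. The components $X_i$ are indexed by $i=\det g\in\F_p^\times$, and $j$ has degree $N$ on each. The group $G$ acts on the right, and $\dia a$ denotes the action of a scalar. Let $M_n$ be the set of integer matrices of determinant $n$, and let $T_n(z,g)=\sum(\alpha z,\alpha g)$, summed over $\alpha\in\SL_2(\Z)\backslash M_n$. Define $C_n$ in the same way using primitive matrices. These correspondences are defined over $\Q$, and
\begin{equation}\label{hecke}
T_n=\sum_{k^2\mid n}\dia kC_{n/k^2},\qquad T_mT_n=\sum_{k\mid(m,n)}k\dia kT_{mn/k^2},\qquad T_n^*=\dia n^{-1}T_n .
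\end{equation}
A \textit{Hecke curve} is a correspondence $T=C_l\gamma$ with $\gamma\in G$. It has degree $\psi(l)$ and maps $X_i$ to $X_{ic}$, where $c=l\det\gamma$ is its \textit{class}. It is \textit{scalar} if $\gamma$ is. The scalar Hecke curves are a basis of a commutative real algebra $\TT$. Inequalities and absolute values in $\TT$ refer to coefficients in this basis, and $m(B)$ is the degree of $|B|$.

Let $J=\operatorname{Pic}^0X$, and let $\cR\subseteq\operatorname{End}_\Q(J)\otimes\mathbb R$ be the span of the Hecke curves. The algebra $\cR\otimes\C$ acts faithfully on the space $S$ of holomorphic differentials on $X(\C)$, and $\dim S\asymp p^4$. Traces are taken on $S$. For $F\in S$ we write $|F|^2=\frac i2F\wedge\overline F$ and $F(z,g)=\sum_nc_F(n,g)e_p(nz)\,dz$.

The Hecke eigensystems $(a_n)$ in $S$ belong to newforms $f$ with character modulo $p$, each with multiplicity at most $p+1$. For these, $\sum_{p\nmid n}a_nq^n$ has level dividing $p^2$. Let $L(f)$ be $L(f,1)$ without its Euler factor at $p$.

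Let $\cX$ be the normalisation of $\PP^1_{\Z[\zeta_p]}$ in $X$. By \cite[Chapters 10, 13]{KM} it is a quotient of a regular scheme by a group of bounded order, and is smooth outside the supersingular points above $p$. Its fibre above $p$ is reduced and has $p+1$ components. These are permuted doubly transitively, pass through every supersingular point, and contain cusps. A point of $X(\Qb)$ is \textit{ordinary} if all its reductions lie in the smooth locus $\cX^{\rm sm}$.

Let $h(y)$ be the absolute Weil height of $j(y)$. We map $y$ to $J(\Qb)\otimes\mathbb R$ by subtracting a cusp on its component. By the Manin--Drinfeld theorem the choice of cusp is irrelevant. The N\'eron--Tate pairing is $\dia{\ ,\ }$. For $t\in\cR$, the function $\dia{ty,y'}$ on $X\times X$ is the height attached to a pullback $\cP_t$ of the canonically metrised Poincar\'e bundle. Its archimedean metrics are flat in each variable. For rational $t$, the N\'eron mapping property shows that on ordinary points the finite metrics of a power of $\cP_t$ come from a line bundle on $\cX^{\rm sm}\times\cX^{\rm sm}$.

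\emph{From now on we fix $0<\eta<1$ and suppose that $x\in X(\Qb)$ is a non-cuspidal point of degree $d\leq p^{2-\eta}$.} Constants may depend on $\eta$. Let $E$ be the corresponding curve over $K=\Q(x)$, let $h=h(x)$ and $d_j=[\Q(j(x)):\Q]$, and let $D$ be the sum of the conjugates of $x$. Let $H\subseteq G$ be the stabiliser of $D$, let $\Sigma$ be its subgroup of scalars, and put $s=|\Sigma|$.

\section{Lower bounds}
This section collects what is needed to bound $\|D\|$ from below. The first lemma uses the method of \cite{HS}.

\begin{lem}\label{height}
The curve $E$ has no CM, and $dh\gg p^3$. In particular $h\gg p^{1+\eta}$.
\end{lem}
\begin{proof}
If $j=j(E)$ were integral, then \cite{HS} would give $p^2\ll d\log d$. So $|j|_{v_0}>1$ at some finite place $v_0$. There $E$ is a Tate curve whose parameter $q$ is a $p$-th power, so $v_0$ contributes at least $p\log2$ to $dh$.

For any $n\geq 2$ distinct points, the local N\'eron functions satisfy
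$$\sum_{i\neq k}\lambda_v(P_i-P_k)\geq-O(n\log^+|j|_v+\delta_vn\log n),$$
where $\delta_v$ is $1$ for archimedean $v$ and $0$ otherwise \cite{HS0,HS}. Take the $n\geq p^2/10$ points $u\in E[p]$ with $\log|u|/\log|q|\in[0,1/10]$ at $v_0$. Their differences have $\lambda_{v_0}\geq\frac12B_2(\frac1{10})\log|j|_{v_0}$, where $B_2(\frac1{10})>0$, and have canonical height zero. Summing over all places gives $p^3\ll d(h+\log p)$.
\end{proof}

\begin{lem}\label{local}
The point $x$ is ordinary. Moreover $2d=d_j|H|$, $s\ll p^{1-\eta}$ and $|H|\ll ps$.
\end{lem}
\begin{proof}
Suppose that $E$ is potentially supersingular at a place above $p$. Over a field of ramification index at most $6d$, the $p^2-1$ non-zero points of $E[p]$ lie in the formal group, and the product of their parameters has the valuation of $p$. Hence $p^2-1\leq6d$, which is false.

Up to $\pm1$, the group $H$ is the Galois image of a model of $E$ over $\Q(j)$. So $2d=d_j|H|$. Over a field of ramification index at most $6d_j$, inertia above $p$ is triangular, with the cyclotomic and trivial characters on the diagonal. Hence the prime-to-$p$ part of $|H/\Sigma|$ is $\gg p/d_j$. This gives $d\gg ps$, and it gives $d\gg p^2$ if $p$ divides $|H|$. So $p\nmid|H|$, and Dickson's classification gives $|H/\Sigma|\ll p$.
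\end{proof}

Let $P$ be the product of the primes up to $z=\log p/\log\log p$, so that $P=p^{o(1)}$. Let $\cN$ be the set of positive integers prime to $pP$. We control isogenies between conjugates by an argument of Elkies \cite{Elk}.

\begin{lem}\label{trees}
We may choose $x$ so that the following holds. The set $\cM$ of those $n$ for which some $C_n\dia ax$ meets $D$ consists of squarefree numbers. For $n\in\cM$ the corresponding $a$ form a coset of $\Sigma$, and each intersection is one point. Furthermore, for each fixed $\delta>0$,
$$\sum_{n\in\cM}n^{-\delta}\lessapprox1,\qquad\sum_{1<n\in\cM\cap\cN}\frac{\tau(n)}n=o(1).$$
\end{lem}
\begin{proof}
Modulo diamond operators, the orbit of $x$ under the scalar Hecke curves is the restricted product of the $\ell$-isogeny trees for $\ell\neq p$. Its stabiliser in $\Gal(\Qb/\Q)$ acts on each tree, and preserves the centre of the finite orbit of $x$ there. In each tree move $x$ to the central vertex, or to the nearer end of the central edge. The new point is still defined over $K$.

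Now $\cM$ records which central edges are flipped. This proves the first assertions, and shows that $\cM$ is a subgroup of $\Q^\times/\Q^{\times2}$ of order at most $d$. So there is a set of $O(\log p)$ primes such that $n\in\cM$ is determined by which of them divide it. With $\ell$ running over this set, the two sums are at most $\prod(1+\ell^{-\delta})$ and $\prod_{\ell>z}(1+2/\ell)-1$. Both estimates follow, the second by splitting the product at $z\log^3z$.
\end{proof}

We will need Mumford's inequality with an explicit error.

\begin{lem}\label{mumford}
Let $y\neq y'$ be non-cuspidal points, with $y$ ordinary. Then
$$\dia{y,y'}\leq\big(h(y)+h(y')+O(\log p)\big)/N .$$
\end{lem}
\begin{proof}
We may assume that the points lie on one component. At each place let $\mathcal G_v$ be the Green function for the pullback of the standard metric on $\mathcal O_{\PP^1}(1)$. Normalise it so that the sum of $\mathcal G_v(y,\cdot)$ over the fibre $j=w$ is $\log^+|j(y)|+\log^+|w|-\log|j(y)-w|$. By the Faltings--Hriljac formula \cite{Fal}, $\dia{y,y'}$ is $(h(y)+h(y'))/N$ minus the weighted sum of the $\mathcal G_v(y,y')$.

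For finite $v\nmid p$, the value $\mathcal G_v$ is an intersection number, so it is non-negative. Above $p$, let $y$ reduce to the component $\Gamma$ of the fibre $\cX_{\mathfrak p}$, and let $\iota\gg1$ be the intersection number of two components. Then $\mathcal G_v(y,\cdot)$ is the local height of
$$\overline y+\frac1{(p+1)\iota}\Big(\Gamma-\frac{\cX_{\mathfrak p}}{p+1}\Big),$$
so it is at least $-O(p^{-3}\log p)$.

At an archimedean place, the minimum principle lets us assume $|j(y)|=|j(y')|=1$. There $\mathcal G_v$ differs by $O(1/N)$ from the hyperbolic Green function $2\pi\int_0^\infty(K_u-1/\mathrm{vol})\,du$. The heat kernel $K_u$ is positive, and on this set $K_1$ is bounded by the level one kernel. Selberg's bound $\lambda_1\geq3/16$ \cite{Sel} then gives $K_u-1/\mathrm{vol}\ll e^{-3u/16}$ for $u\geq1$. Splitting the integral at $100\log p$ gives $\mathcal G_v\geq-O(\log p/N)$.
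\end{proof}

For $t\in\cR$ commuting with $G$, let $\omega_t=\frac2{p-1}j_*\sum_F|tF|^2$, where $F$ runs over an orthonormal basis of $S$. This is a measure on $\C$ of mass $2\tr(t^*t)/(p-1)$.

\begin{lem}\label{diag}
\begin{itemize}
\item[a)] A Hecke eigenform $F\in S$ of norm $1$ satisfies $\sum_g|c_F(1,g)|^2\lessapprox p^{-2}$ and $\int_X\log(2+|j|)|F|^2\lessapprox1$.
\item[b)] Let $y$ be ordinary and non-cuspidal, and let $h_{\rm fin}(y)$ be the finite part of $h(y)$. Averaging over complex embeddings $\sigma$,
$$N\|ty\|^2=\omega_t(\C)h_{\rm fin}(y)+\operatorname{avg}_\sigma\int\log|j(y)^\sigma-w|\,d\omega_t(w).$$
\item[c)] We have $\|x\|^2\asymp h$.
\end{itemize}
\end{lem}
\begin{proof}
a) Put $m_n=\sum_g|c_F(n,g)|^2$. For $p\nmid n$,
\begin{equation}\label{coef}
c_{T_nF}(1,g)=c_F\big(n,\sm100ng\big),
\end{equation}
so $m_n=|a_n|^2m_1$. By Rankin--Selberg unfolding, $\sum m_nn^{-1-u}$ has residue $\asymp p^{-2}$ at $u=1$. As $L(\operatorname{ad}f,1)\gg p^{-\epsilon}$ \cite{HL}, we get $m_1\lessapprox p^{-2}$. The integral is $\ll1+\sum_{n<p}m_np^2/n^2\lessapprox1$.

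b) We may take $t$ rational. The left side is the height for the product of the $N$ translates of the restriction of $\cP_{t^*t}$ to the diagonal. This product is $j^*\mathcal O(\omega_t(\C))$, with curvature $j^*\omega_t$. At a finite place, the ratio of its metric to the standard one is constant on each component of the fibre of $\cX^{\rm sm}$. By symmetry the ratio is the same on all components. So the formula holds up to a constant, and evaluation at a cusp shows that the constant is zero.

c) The mass of $\omega_1$ is $\asymp N$. The mean value inequality and the maximum principle at the cusps bound the Bergman kernel, so $\omega_1$ is at most $O(N)$ times the hyperbolic measure. Hence $\int\log^+|w_0-w|^{-1}d\omega_1\ll N$ for all $w_0$. With a), the integral in b) is therefore $\omega_1(\C)\log^+|j^\sigma|+O^*(N)$. Now use Lemma \ref{height}.
\end{proof}

\begin{prop}\label{lower}
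We have $\|D\|^2\gg dh$.
\end{prop}
\begin{proof}
Each component contains $d/(p-1)=o(p)$ points of $D$. By Lemma \ref{diag} c), it suffices to show that $\dia{y,y'}\geq-O(h/p)$ for distinct $y,y'\in D$ on one component.

Let $r$ be an even integer near $c_0p$, with $c_0>0$ a small constant. For $k\bmod r$ and $(u,v)\in\frac1p\Z^2$ put
$$\vartheta_k(z;u,v)=\sum_{n\equiv k\ (r)}\exp2\pi i\Big(\frac{(n+ru)^2z}{2r}+(n+ru)v\Big).$$
Consider the matrix with entries $\vartheta_k(z;u,v)\vartheta_{k'}(z';u,v)$, whose $p^2$ rows are indexed by $(u,v)\bmod\Z^2$ and whose $r^2$ columns are indexed by $(k,k')$. It evaluates the sections of $\mathcal O(r,r)$ on $E_z\times E_{z'}$ at the graph $\Lambda$ which matches the two level structures.

At $(y,y')$ this matrix has rank $r^2$. Otherwise, Philippon's zero estimate \cite{Phi} gives a proper abelian subvariety $A$ with $[\Lambda:\Lambda\cap A]\deg_{\mathcal O(r,r)}A\ll r^2$. For small $c_0$, this forces $A$ to be an elliptic curve containing $\Lambda$ whose two projections have degree less than $p$. By the Weil pairing these degrees are congruent modulo $p$, hence equal. So $y'\in C_n\dia ay$ with $n$ a square. Lemma \ref{trees} gives $n=1$, and then $a^2=1$ and $y'=y$.

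Let $\Theta(z,z')$ be a maximal minor which is non-zero at $(y,y')$. The antisymmetric section of $\mathcal O(2,2)$ vanishes on $\Lambda$ when $z=z'$. The multiples of its $k$-th power form a subbundle of rank $(r-2k)^2$. So $\Theta$ vanishes along $z=z'$ to order $m\geq\sum_{1\le k<r/2}(r-2k)^2\gg r^3$.

By the theta transformation formula, a power $\phi=(\Theta/(\Delta(z)\Delta(z'))^{r^2/24})^e$ is a modular function of level $p$ in each variable. Its expansions at all cusps are determinants of the same shape, with cyclotomic integer coefficients. The norm of $\phi(y,\cdot)$ is a non-zero polynomial in $j$ of degree $O(eNr^2)$. As functions of $y$, its coefficients are integral over $\Z[j]$, with poles of order $O(eNr^2)$ in $j$. With Hadamard's inequality at the archimedean places, its height is $O(eNr^2(h+\log p))$.

The non-cuspidal zeros of $\phi(y,\cdot)$ thus consist of $em$ copies of $y$ and $O(eNr^2)$ further points, of total height $O(eNr^2h)$. None of them is $y'$. Pairing this principal divisor with $y'$ and applying Lemma \ref{mumford} gives $em\dia{y,y'}\geq-O(er^2h)$.
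\end{proof}

\section{Upper bounds}
Here we give the tools for bounding pairings of $D$ with its Hecke translates. Put $\lambda(B)=\dia{BD,D}/(dh)$. For $B\in\TT$, let $\kappa(B)$ be the coefficient of $x$ in the divisor $BD$. Both functionals are non-negative on elements $B^*B$, and so satisfy the Cauchy--Schwarz inequality. By Lemma \ref{trees}, $\kappa(\dia aT_l)$ is at most $1$, and is zero unless the squarefree part of $l$ lies in $\cM$.

\begin{prop}\label{pos}
Let $B\geq0$ involve only $C_n$ with $n\leq p^{10}$. Put $\beta(B)=C\big(\kappa(B)+m(B)p^{-2-\eta}\big)$ for a suitable constant $C$. Then $\lambda(B)\leq\beta(B)$. If $B'\in\TT\otimes\C$ and $|B'|\leq B$, then $|\lambda(B')|\leq2\beta(B)-\lambda(B)$.
\end{prop}
\begin{proof}
By Faltings' isogeny estimate, the points of $BD$ have height $O(h)$. Each lies on the same component as $d/(p-1)$ points of $D$. Lemmas \ref{mumford} and \ref{diag} c) now give the first claim. The second follows because $\beta$ and $\beta-\lambda$ are non-negative on each Hecke curve.
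\end{proof}

\begin{thm}[Kato, {\cite[Corollary 14.3]{Kato}}]\label{kato}
If $L(f)\neq0$, then the $f$-eigenspace of $J(\Q)\otimes\C$ is zero.
\end{thm}

Put $Q_0=(pP\log p)^2$ and $Q=Q_0\log^2p=p^{2+o(1)}$. Define
$$\mathbf L=\sum_{n\in\cN,\ n\leq Q}\frac{e^{-n/Q_0}}nT_n .$$
The form $\sum_{n\in\cN}a_nq^n$ has level dividing $(pP)^2$. Integrating it along the imaginary axis and using the functional equation shows that $\mathbf L(f)=O(p^{-10})$ whenever $L(f)=0$. Theorem \ref{kato} therefore gives
\begin{equation}\label{first}
\lambda(\mathbf L)=o(1).
\end{equation}

Fix a smooth $V\geq0$ which is supported in $[1/2,3]$ and equals $1$ on $[1,2]$. Put $\Phi_M=\sum_mV(m/M)T_m/m$. Mellin inversion and the approximate functional equation \cite[Theorem 5.3]{IK} give, for $1\le M\leq p^3$,
\begin{equation}\label{afe}
|L(f)|+|\Phi_M(f)|\ll_\epsilon p^{O(\epsilon)}\Big(1+\int_{|v|\leq p^\epsilon}|\Pi_v(f)|\,dv\Big),\qquad\Pi_v=\sum_{n\leq p^{1+\epsilon}}\frac{T_n}{n^{1+\epsilon+iv}} .
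\end{equation}

\begin{lem}\label{small}
Let $Z\geq0$ involve only $C_n$ with $n\leq p^3$. Suppose that $m(Z)\lessapprox p$, $m(Z)M\lessapprox p^2$ and $\kappa(Z^*Z)\lessapprox p^{-\delta}$, where $0<\delta\leq\eta$. If $|B'|\leq Z\Phi_M$, then $\lambda(B')\lessapprox p^{-\delta/2}$.
\end{lem}
\begin{proof}
For $\Pi=\sum_{n\leq p^3}T_n/n$, the relations \eqref{hecke} and Lemma \ref{trees} give
$$\kappa(\Pi^*\Pi)\leq\sum_{k\leq p^3}\frac1k\sum_{l\le p^6}\frac{\tau(l)}l\max_a\kappa(\dia aT_l)\lessapprox1 .$$
So $\lambda(\Pi_v^*\Pi_v)\ll p^{O(\epsilon)}$ by Proposition \ref{pos}, and $\lambda(\Phi_M^*\Phi_M)\lessapprox1$ by \eqref{afe}. The same proposition gives $\lambda(Z^*Z)\lessapprox p^{-\delta}$. By Cauchy--Schwarz, both $\lambda(Z\Phi_M)$ and $\kappa(Z\Phi_M)$ are $O^*(p^{-\delta/2})$. Apply Proposition \ref{pos} once more.
\end{proof}

\section{Results on traces}
We want the analogue of \eqref{first} for the operator
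$$B_0=\Theta_0\sum_{m\in\cN,\ m\leq Q}\frac{\tau(m)}{\psi(m)}C_m,\qquad\text{where}\quad\Theta_0=\sum_{k\in\cN}\frac{\dia k}{k^2}.$$
In this section we replace $B_0$ by an operator which is nearly orthogonal to every Hecke curve. A \textit{profile} is a function $\theta\geq1/p$ on $\F_p^\times$ with $\sum_c\theta(c)\lessapprox1$. We put $\delta_T=1$ if $T$ is scalar and $\delta_T=0$ otherwise.

\subsection{Bounds obtained by counting fixed points}

\begin{lem}\label{fix}
Let $\Theta\geq0$ be a combination of diamond operators with $m(\Theta)\lessapprox1$. Let $B=\sum b_TT\in\TT$ satisfy
$$|B|\leq\Theta\sum_{k^2m\leq Q}\frac{\dia k^{-1}C_{k^2m}}{k^2m}.$$
There is a profile $\theta$ such that every $T=C_l\gamma$ of class $c$ with $l\leq p^3$ satisfies
$$\tr(BT^*)=b_T\psi(l)\dim S+O^*\big(p^3l\theta(c)+p^3\delta_T\big).$$
The last term can be omitted if $B$ involves only $C_n$ with $n\leq p$.
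\end{lem}
\begin{proof}
First let $C_n\gamma\neq1$, with $n\leq p^6$. Its trace is zero unless its class is $1$. In that case the Lefschetz formula says that twice the trace is $2(p-1)\psi(n)$ minus the number of fixed points.

Non-cuspidal fixed points are simple. They come from conjugacy classes of elliptic $\alpha\in M_n$, together with $g\in G$ such that $g\gamma^{-1}g^{-1}=\alpha$. Fixed cusps come from factorisations $n=n_1n_2$ for which $g\gamma^{-1}g^{-1}$ is upper triangular with diagonal $\pm(n_1,n_2)$. Their multiplicity is at most $\min(n_1,n_2)$.

If $\gamma$ is not scalar, there are $O(p^2)$ choices of $g$ or of the cusp. There are $O(1+\sqrt n/p)$ possible traces of $\alpha$, each with $O^*(\sqrt n)$ classes. Hence $\tr(C_n\gamma)\lessapprox pn+p^2\sqrt n$.

If $\gamma=\dia a$, there are $O(p^4)$ choices of $g$ and $O(p^3)$ cusps. The trace $u$ of $\alpha$, or $u=\pm(n_1+n_2)$, satisfies $u\equiv2/a\pmod p$ and $u^2\equiv4n\pmod{p^2}$. The quadratic form of $\alpha$ is divisible by $p$, so each $u$ gives $O^*(\sqrt n/p)$ classes. Summing over these $u$ with $|u|\leq n+1$,
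$$\tr(C_n\dia a)\lessapprox pn+p^3\sum_u\frac n{\sqrt n+|u|}.$$

By translation we may take $\Theta=1$. Expand $BT^*$ using \eqref{hecke}. The identity gives the main term, and only $m\equiv c\pmod p$ contribute. The bounds $pn+p^2\sqrt n$ contribute
$$\lessapprox\sum_{k^2m\leq Q,\ m\equiv c}\Big(pl+\frac{p^2\sqrt l}{k\sqrt m}\Big)\lessapprox p^2l .$$
For $\gamma=\dia a$, it remains to sum $p^3l/(k\sqrt{ml}+|u|)$ over the triples $(k,m,u)$ with $u\equiv2kla\pmod p$ and $u^2\equiv4k^2ml\pmod{p^2}$. After lifting $a$ to $\Z$, these conditions imply
\begin{equation}\label{cong}
u\equiv k(la+m/a)\pmod{p^2}.
\end{equation}
Write $m=m_1m_0^2$ with $m_1$ squarefree. The triples with $u^2=4k^2ml$ contribute $O^*\big(p^3l\sum_{m\equiv c}1/(m_1m_0)\big)$, and this sum is bounded by a profile.

We count the other triples in dyadic ranges $k\asymp k_0$, $m\asymp M$ and $k\sqrt{ml}+|u|\asymp U$. Necessarily $U\gg p$.

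If $M\leq p$, there are $O(1)$ values of $m$. For each, \eqref{cong} puts $(k,u)$ in a lattice of determinant $p^2$. If the points are not all proportional, there are $O(k_0U/p^2)=O^*(U/p)$ of them. Otherwise they are multiples of one lattice vector. Its discriminant $u^2-4k^2ml$ is a non-zero multiple of $p^2$, so there are $O(U/p)$ multiples.

If $M>p$, two solutions with the same $k$ differ by $(pm',pu')$, where $u'\equiv km'/a\pmod p$ and $|km'|\lessapprox p$. By the divisor bound, there are $O^*(U/p)$ triples $(k,m',u')$ with $m'\neq0$. There are $O(k_0+k_0U/p^2)$ with $m'=0$. Since $k_0\ll U/\sqrt{pl}$, this range contributes $O^*(p^2l+p^{5/2}\sqrt l)=O^*(p^2l+p^3)$.
\end{proof}

\subsection{Bounds obtained from the Bergman kernel}
The next lemma is a relative trace formula of the kind used in \cite{RR}.

\begin{lem}\label{rtf}
There is a central $A_0\in\cR\otimes\C$ which kills $D$, whose eigenvalues on each $f$-eigenspace are $O^*(|L(f)|^2)$, and which for $n\leq p^{10}$ satisfies
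$$\frac{\tr(A_0(T_n\gamma)^*)}{\dim S}=\begin{cases}\displaystyle\tau(n)\sum_{k<p,\ k\equiv\pm\xi}\frac1k+O^*\Big(\frac1p+\frac n{p^2}\Big)&\text{if }\gamma=\dia\xi,\\ O^*(n/p^2)&\text{if $\gamma$ is not scalar.}\end{cases}$$
\end{lem}
\begin{proof}
On each $G$-isotypic part $S'$ of each $f$-eigenspace, let $A_0$ be the scalar
$$\frac{p^2\dim S}{4\pi\dim S'}\,L(f)^2\sum_F|c_F(1,1)|^2,$$
summed over an orthonormal basis of $S'$. The first two claims follow from Theorem \ref{kato} and Lemma \ref{diag} a). By Schur's lemma, the quotient in the statement is the average, over the conjugacy class of $\gamma$, of
$$\Lambda(\gamma)=\frac{p^2}{4\pi}\sum_FL(f)^2\,c_{(T_n\gamma)^*F}(1,1)\,\overline{c_F(1,1)} .$$
Here $F$ runs over an orthonormal eigenbasis of $S$.

Put $Y=p^{100}$, $w(k)=e^{-2\pi k/(pY)}-e^{-2\pi kY/p}$ and $I_g=\int_{i/Y}^{iY}F(\cdot,g)$. Up to a negligible error, $L(f)=\sum_{p\nmid k}w(k)a_k/k$. So \eqref{coef} and Fourier inversion modulo $p$ give, up to such errors,
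$$L(f)c_F(1,1)=\frac{2\pi}{ip^2}\sum_{g=\sm1v0u}e_p(v)I_g,\qquad\overline{L(f)}c_F(1,1)=\frac{2\pi}{ip^2}\sum_{g'=\sm{u'}{v'}01}e_p(v'/u')I_{g'} .$$
Insert the Poincar\'e series of the Bergman kernel $-\pi^{-1}(z-\overline{z'})^{-2}$. For the rest of this proof, $a,b,c,d$ are the entries of $\alpha\in M_n$. We obtain
$$\Lambda(\gamma)=\frac\pi{p^2}\sum_\alpha\mathcal K(\alpha)\mathcal I(\alpha),\qquad\mathcal I(\alpha)=-\frac n\pi\iint_{[1/Y,Y]^2}\frac{dy\,dy'}{(b-cyy'+i(ay+dy'))^2},$$
where $\mathcal K(\alpha)$ is the sum of $e_p(v-v'/u')$ over the solutions of $\alpha g=ng'\gamma$.

The series is ordered by $c$, as in Petersson's formula. Weil's bound lets us discard $|c|>p^{C}$, and then trivial estimates let us discard all $\alpha$ with an entry larger than a fixed power of $p$. The denominator has absolute value at least $2yy'(n+|bc|)$. Hence $\mathcal I(\alpha)\lessapprox n/(n+|bc|)$.

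If one entry of $\alpha$ is zero, there are $2\tau(n)$ choices for the two entries with product $\pm n$, and the fourth entry is free. Sum it over a class $r\bmod p$ by Poisson summation, after inverting $y$ or $y'$ if necessary. The sum of $\mathcal I$ is a series $\sum_{k\geq1}w_ke_p(\pm kr)/k$. Here $w_k$ is independent of $r$, and $\sum|w_k|/k\lessapprox1$.

\emph{Scalar $\gamma=\dia\xi$.} Here $\mathcal K(\alpha)=p\,e_p(-\xi b)$ if $p\mid c$, and is zero otherwise. By Poisson summation, the terms with $c=0$ contribute
$$\sum_{ad=n,\ a>0}\ \sum_{k\equiv\pm\xi}\frac{w(ka)w(kd)}k ,$$
which is the main term up to $O^*(1/p)$. The terms with $b=0\neq c$ contribute $O^*(1/p)$. By the divisor bound, the others contribute $O^*\big(p^{-1}\sum_{b,\ p\mid c}n/|bc|\big)=O^*(n/p^2)$.

\emph{Non-scalar $\gamma$.} Let $r$, $t_0$ and $\delta$ be the lower left entry, trace and determinant of $n\gamma$.

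Suppose that $r=0$. If the diagonal entries differ, then $\Lambda(\gamma)=0$, because the two functionals transform by different characters of the unipotent group. If they agree, $\Lambda(\gamma)$ is its value at a scalar times a non-trivial $p$-th root of unity. These roots have average $-1/(p-1)$, and such $\gamma$ form a proportion $1/(p+1)$ of the class. Their contribution is $O^*(n/p^2)$.

The non-zero values of $r$ occur equally often in the class. For these, $\mathcal K(\alpha)=0$ unless $c\equiv r$, and then
$$\mathcal K(\alpha)=\sum_{u\in\F_p^\times}e_p\Big(\frac{t_0-du-a\delta/(nu)}r\Big).$$
So $|\mathcal K(\alpha)|$ has average at most $1$, and the terms with $abcd\neq0$ contribute $O^*(n/p^2)$.

If $a=0$, then $\mathcal K(\alpha)e_p(-t_0/r)$ is $p-1$ or $-1$ according as $p\mid d$ or not. Summing over $d$ and averaging over $r$ gives $O^*(p^{-2})$. The case $d=0$ is the same. If $b=0$, we get $O^*(p^{-2})$ provided that, for every $k$,
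$$\sum_{u,r\in\F_p^\times}e_p\Big(\frac{t_0-u-\delta/u}r+kr\Big)\ll p .$$
This is clear if $p\mid k$. Otherwise it is a sum of Kloosterman sums along a rational function of degree $2$. The bound then follows from \cite{Del}, since the Kloosterman sheaf has geometric monodromy group $\SL_2$ \cite{Katz}.
\end{proof}

\subsection{Removing the main terms}

\begin{prop}\label{decomp}
There are a central $t\in\cR$ and a function $\theta\geq1/p$ with $\sum_c\theta(c)\leq p^{\eta/10}$ such that
$$\lambda(B_0)=-\lambda(t)+o(1),\qquad\tr(t^*t)\leq p^{4+\eta/10}/s,\qquad|\tr(tT^*)|\leq p^3l\theta(c)$$
for every $T=C_l\gamma$ of class $c$ with $l\leq p^3$.
\end{prop}
\begin{proof}
Let $R=p^{\eta_1}$, where $\eta_1>0$ is small in terms of $\eta$. Below, $C$ denotes absolute constants. For a formal series $U=\sum u(n,a)T_n\dia a/n$, with $a$ taken up to sign, put $[U,T_n\dia a]=u(n,a)$. By \eqref{hecke}, $[ZU,T]=[U,Z^*T]$ for $Z\in\TT$. The main term in Lemma \ref{rtf} is the pairing with $\big(\sum_{k<p}\dia k/k\big)U_0$, where
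$$U_0=\sum_n\frac{\tau(n)T_n}n=\prod_{\ell\neq p}\frac{1-\dia\ell/\ell}{(1-T_\ell/\ell+\dia\ell/\ell)^2}.$$
The numerators have inverses with $m\leq2$. Comparing Euler factors at the primes dividing $kP$, we find
$$\dia k^{-1}\sum_{m\in\cN}\frac{\tau(m)T_{k^2m}}{k^2m}=Z_kU_0,$$
where $Z_k\in\TT$ has indices and coefficients bounded by $(kP)^C$. Let $A$ be the real part of
$$\Theta_0\Big(\sum_{k\leq R}\frac{\mu(k)\dia k}k\Big)\Big(\sum_{k\leq R}Z_k\Big)A_0 .$$
It kills $D$. The product of $\sum_{k\leq R}\mu(k)\dia k/k$ and $\sum_{k<p}\dia k/k$ is $1+\Theta_1$, with $|\Theta_1|\leq\sum_{R<k\leq Rp}\tau(k)\dia k/k$. Put
$$B=(1+\Theta_1)\Theta_0\sum_{k^2m\leq Q,\ m\in\cN}\frac{\varepsilon(k)\tau(m)}{\psi(k^2m)}\dia k^{-1}C_{k^2m},\qquad\varepsilon(k)=\sum_{k'\mid k,\ k'\leq R}\mu(k/k').$$

Since $C_l=\sum_{k^2\mid l}\mu(k)\dia kT_{l/k^2}$, the main terms that Lemma \ref{rtf} gives for $A$ and Lemma \ref{fix} gives for $B$ agree when $l\leq Q$. For $l>Q$ the main term is absorbed by the error. So, for some profile $\theta_1$,
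$$\tr((A-B)T^*)\lessapprox R^C\big(p^3l\theta_1(c)+p^3\delta_T\big).$$
The last term matters only for $l\leq p$. By the final assertion of Lemma \ref{fix}, we can remove it by subtracting some $B'\in\TT$ with
$$|B'|\lessapprox\Theta_2\sum_{l\leq p}\frac{C_l}l,\qquad\Theta_2=\frac{R^C}p\sum_a\dia a .$$
Then $t=(A-B-B')\cdot\frac1s\sum_{a\in\Sigma}\dia a$ satisfies the third claim.

For the second claim we use the large sieve. For newforms of one character and sums of length $O^*(p^2)$, it states that
$$\sum_f\Big|\sum_nb_na_n/\sqrt n\Big|^2\lessapprox p^2\sum_n|b_n|^2.$$
It follows from Petersson's formula as in \cite[Theorem 7.26]{IK}, with Weil's bound used to discard moduli above a fixed power of $p$. By \eqref{afe} it gives $\sum_f|L(f)|^4\lessapprox p^2$, and it applies directly to $B$ and $B'$. There are fewer than $p/s$ characters trivial on $\Sigma$, and the multiplicities are at most $p+1$. Hence $\tr(t^*t)\lessapprox R^Cp^4/s$.

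It remains to show that $\lambda(B-B_0+B')=o(1)$. We have $\varepsilon(k)=0$ for $1<k\leq R$, and $C_{k^2m}\leq T_{k^2}T_m$. So $|B-B_0+B'|$ is bounded by a sum of $O^*(1)$ operators $Z\Phi_M$ with $m(Z)\lessapprox p$ and $m(Z)M\lessapprox p^2$. Up to a combination of diamond operators with $m\lessapprox1$, each $Z$ is one of
$$\sum_{k_0\leq k<2k_0}\frac{\dia k^{-1}T_{k^2}}{k^2}\quad(R\leq k_0\leq\sqrt Q),\qquad\Theta_2,\qquad|\Theta_1| .$$
By Lemma \ref{small}, we only need a power saving for $\kappa(Z^*Z)$.

In the first case, $\kappa(Z^*Z)\lessapprox k_0^{-4}\sum\gcd(k,k')^2\ll1/R$. In the second it is $O^*(R^{2C}s/p)$, and Lemma \ref{local} applies. In the third it is $O^*(\max\sum1/k)$, with the sum over $R<k\leq Rp$ in a coset of $\Sigma$. Suppose that a coset contains $n_0$ integers in $[k_0,2k_0]$, where $R\leq k_0\leq Rp$. Products of $\nu=\lceil1/\eta_1\rceil$ of them lie in a single coset, so $n_0^\nu\lessapprox k_0^\nu s/p$ by the divisor bound. Thus $n_0/k_0\lessapprox p^{-\eta/\nu}$, which suffices.
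\end{proof}

\section{Vojta's inequality for points of equal height}\label{sec:V}
The only term left to estimate is $\lambda(t)$. Write $t=\sum t_c$, where $t_c$ is the part of class $c$. Fix one surface $Y=X_i\times X_{ic}$, and let $\mathbf F$ be the sum of its two fibre classes. Put
$$\|t_c\|^2=\frac{\tr(t_c^*t_c)}{p-1},\qquad\nu_c=\frac1N\int\log(2+|w|)\,d(\omega_{t_c}+\omega_{t_c^*}).$$
Then $\|t_c\|^2\ll N\nu_c$. Since $\omega_t=\sum\omega_{t_c}$, Lemma \ref{diag} a) gives $\sum_c\nu_c\lessapprox p^{\eta/10}/s$. We enlarge $\theta$ so that
\begin{equation}\label{theta}
\theta(c)\geq s\nu_c,\qquad\sum_c\theta(c)\leq p^{\eta/5}.
\end{equation}
Put $a_c=Cp^2\theta(c)$, with $C$ a large constant. As $\theta\geq1/p$, we have $a_c\geq1000\|t_c\|$.

\subsection{Curves of small degree}
For an integral curve on $Y$, its \textit{orbit} is the union of those of its images under $\Gal(\Qb/\Q)\times G$ which lie on $Y$. Here $G$ acts diagonally. The proof of the next lemma uses ideas from \cite{KeM} and \cite{CU}.

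\begin{lem}\label{curves}
Let $\mathbf C$ be the orbit of a curve which is not a fibre. If $e=\mathbf C\cdot\mathbf F\leq N/1000$, then $\mathbf C$ consists of the Hecke curves $C_l\gamma$, for one $l\leq p^3$ and for $\gamma$ in one conjugacy class.
\end{lem}
\begin{proof}
The orbit extends to a correspondence on $X$ which is defined over $\Q$ and commutes with $G$. By the Eichler--Shimura relation it commutes with $T_2$ on $J$. So for $y,y'$ on one component,
$$T_2\mathbf Cy+\mathbf CT_2y'\sim\mathbf CT_2y+T_2\mathbf Cy' .$$
These divisors have degree at most $6e$, while the gonality is at least $7N/800$ \cite{Abr}. Hence they are equal, and $T_2\mathbf C=\mathbf CT_2$ as correspondences.

Consider the finite set of non-cuspidal $y$ above which some branch of $\mathbf C$ is ramified or takes a cuspidal value. Since $T_2$ is \'etale away from the cusps, this set is stable under $T_2^*$. It is therefore empty. The same holds for the transpose of $\mathbf C$. So each component is the image of the graph of an automorphism of $\mathbb H$ that commensurates $\Gamma(p)$, that is, of a primitive $\alpha\in M_l$.

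Suppose that $p\mid l$. Then both projections have degree at least $p$. Also $\alpha$ is not scalar modulo $p$, so the orbit has at least $(p^2-1)/4$ components. This gives $e\geq N$, a contradiction.
\end{proof}

Call a pair $(y,y')$ \textit{special} if it lies on a scalar Hecke curve $C_l\dia a$ with $l\leq p^3$. Let $W_c\subset Y$ be the set of diagonal $G$-translates of the non-special pairs in $D\times D$. For a finite $W\subset Y$, let $\mathbf E_W$ be the exceptional divisor of the blow-up at $W$.

\begin{lem}\label{nef}
Put $\rho_c=p^{\eta/2}a_c/N$. The classes $a_c\mathbf F\pm\cP_t$ and $a_c\mathbf F-\rho_c\mathbf E_{W_c}$ are nef.
\end{lem}
\begin{proof}
A fibre has degree zero for $\cP_t$ and contains at most $d/(p-1)$ points of $W_c$. So it is not negative for these classes. If any other curve is negative, then so is every component of its orbit $\mathbf C$. Put $e=\mathbf C\cdot\mathbf F$, and let $m_w$ be the multiplicities of $\mathbf C$. No component is rational, so adjunction gives
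$$\sum_wm_w(m_w-1)\leq\mathbf C^2+Ne\leq e^2-2\|u\|^2+Ne,$$
where $u$ is the homomorphism of Jacobians defined by $\mathbf C$.

For the first two classes, negativity gives $a_ce<2\|t_c\|\|u\|$. So $\|u\|>500e$, and hence $e\leq N/1000$. By Lemma \ref{curves} the components are Hecke curves $T$. But $|\cP_t\cdot T|=2|\tr(tT^*)|/(p-1)\leq a_c\mathbf F\cdot T$ by Proposition \ref{decomp}.

For the third class, negativity gives $\sum_{W_c}m_w>Nep^{-\eta/2}$. We have $|W_c|\ll p^2d^2\ll N^2p^{-2\eta}$. Either $\sum m_w\leq2|W_c|$, or $\sum m_w(m_w-1)\geq(\sum m_w)^2/(2|W_c|)$. In both cases $e=o(N)$, so Lemma \ref{curves} applies. The class of $\gamma$ is not scalar, by the definition of $W_c$, so $e\gg p^2\psi(l)$.

On the other hand, the points of $W_c$ have at most $Nd_j$ first coordinates. Each of these has at most $|H|\psi(l)$ partners in $W_c\cap\mathbf C$. The multiplicities are $1$ because $E$ has no CM. So $\sum m_w\leq2Nd\psi(l)\ll Nep^{-\eta}$, a contradiction.
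\end{proof}

\subsection{The inequality}
We use normalised arithmetic degrees and the slope inequality of \cite{Bost}. In the next lemma, constants may depend on $p$ and $\alpha$, but not on $\mathcal Q$, $e$ or $r$.

\begin{lem}\label{lines}
Let $\mathcal Q\in\operatorname{Pic}^0X_i$ carry its canonical metrics, rigidified at a cusp. Put $\mathcal Q(e)=\mathcal Q\otimes j^*\mathcal O(e)$, and let $e$ be large.
\begin{itemize}
\item[a)] For $\mathcal Q$ over $\Qb$ and the supremum norms, $\hdeg H^0(\mathcal Q(e))\geq-\frac12\|\mathcal Q\|^2-O(e\log e)$.
\item[b)] Let $\alpha\in\Q^\times$ and $r\geq3e/2$. There is a fixed binary form $\mathfrak d$, vanishing only at $j=0,1728,\infty$, such that for all $\mathcal Q$ and $\sigma\in H^0(\mathcal Q(e))$ over $\C_v$,
$$\sup\|\sigma\mathfrak d\|_v\leq C_v\max_{j^r=\alpha}\|\sigma\|_v,\qquad\text{where}\quad\sum_v\log C_v=O(\log r).$$
\end{itemize}
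\end{lem}
\begin{proof}
Fix a large $e_0$. We use the fact that bounded adelic metrics on a vector bundle over a projective variety are equivalent.

a) The determinant of $H^0(\mathcal Q(e_0))$ defines the inverse of a theta bundle on $\operatorname{Pic}^0X_i$. It is symmetric up to torsion, since the canonical class is cuspidal up to torsion. So this space has degree $-\frac12\|\mathcal Q\|^2+O(1)$, and the same holds for $e_0-1$. Multiplication by binary monomials gives an exact sequence
$$0\to H^0(\mathcal Q(e_0-1))^m\to H^0(\mathcal Q(e_0))^{m+1}\to H^0(\mathcal Q(e_0+m))\to0 .$$
The first map does not decrease norms and the second does not increase them, apart from a factor $O(m)$ at archimedean places. The claim follows.

b) Pair $\sigma$, by the trace along $j$, with the sections $\sigma'$ of $\mathcal Q^{-1}(e_0)$ of norm at most $1$. This defines a map of bundles on $\operatorname{Pic}^0X_i\times\PP^1$ which is injective on fibres away from the branch points. So for a suitable $\mathfrak d$, the quantity $\|\sigma\mathfrak d\|$ is bounded by an adelic constant times $\sup_{\sigma'}\|\operatorname{Tr}(\sigma\sigma')\|$. Each trace is a polynomial in $j$ of degree less than $r$. We recover its coefficients from its values at the roots of $j^r=\alpha$ by Fourier inversion.
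\end{proof}

\begin{prop}\label{vojta}
Let $W\subset Y$ be a finite set of pairs of $G$-translates of points of $D$. Let $a\geq a_c$ and $\rho>0$, and suppose that $a\mathbf F-\rho\mathbf E_W$ is nef. Then
$$\sum_{(y,y')\in W}|\dia{ty,y'}|\ll|W|\Big(\frac aN+\rho\Big)h+\frac{a\nu_c}{\rho^2}.$$
\end{prop}
\begin{proof}
By approximation we may take $t$ rational. By splitting $W$ and changing the sign of $t$, we may assume that all the pairings are $\leq0$.

We first construct a grid. By Hilbert's irreducibility theorem, choose multiplicatively independent $\alpha_1,\alpha_2\in\Q$, with $|\alpha_k|_p>1$, such that the fibre of $Y$ over $(\alpha_1,\alpha_2)$ is one Galois orbit over $\Q(\zeta_p)$. Finitely many good primes $\mathfrak q$ have Frobenius elements meeting every conjugacy class of $\operatorname{PSL}_2(\F_p)^2$. Let $r$ tend to infinity through primes congruent to $1$ modulo all $\operatorname{Nm}\mathfrak q-1$.

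The field $\Q(\zeta_p,\alpha_1^{1/r},\alpha_2^{1/r})$ has degree $r^2$ over $\Q(\zeta_p)$. Above each $\mathfrak q$ it has a prime of degree one at which $\alpha_k^{1/r}\equiv\alpha_k$. So the same Frobenius classes occur for the fibre over $(\alpha_1^{1/r},\alpha_2^{1/r})$. Hence, if $Z_k=\{j^r=\alpha_k\}$, then $Z_1\times Z_2\subset Y$ is a single Galois orbit. Fibres of $j$ have class zero, so $\dia{ty,y'}=0$ on $Z_1\times Z_2$. By Lemma \ref{diag} b), $\|t_cy\|^2$ and $\|t_c^*y'\|^2$ are at most $\nu_c+o(1)$ there.

Choose $e=r/2+O(1)$ and $n=rN/(6a)+O(1)$ such that $\cL=\cP_{nt}\otimes(j\times j)^*\mathcal O(e,e)$ is a line bundle. Let $Z$ be the union of the fibres of $Y$ over $Z_1$ and $Z_2$. By Lemma \ref{nef}, $\cL(-Z)$ is anti-ample. Kodaira vanishing gives $H^0(Y,\cL)=H^0(Z,\cL)$.

Let $\mathcal T$ be the orthogonal sum of the fibres of $\cL$ over $Z_1\times Z_2$. Let $\mathcal S_1,\mathcal S_2\subseteq\mathcal T$ be the spaces of sections on the two families of fibres. We have shown that
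$$\mathcal H:=H^0(Y,\cL)=\mathcal S_1\cap\mathcal S_2 .$$
Every line in the sum $\mathcal T$ has bounded degree, so every subspace of $\mathcal T$ has degree at most $o(n^3)$. There are $2rN\ll an$ fibres. By Lemma \ref{lines} a) and the supermodularity of degrees,
\begin{equation}\label{low}
\hdeg\mathcal H\geq\hdeg\mathcal S_1+\hdeg\mathcal S_2-\hdeg(\mathcal S_1+\mathcal S_2)\geq-O(n^3a\nu_c)-o(n^3).
\end{equation}

Now filter $\mathcal H$ by the order of vanishing along $W$, up to $\rho n$. By the nefness assumptions and Kawamata--Viehweg vanishing, the $k$-th graded piece is all of
$$\bigoplus_{(y,y')\in W}\cL_{(y,y')}\otimes\operatorname{Sym}^k(\Omega_y\oplus\Omega_{y'}).$$
Metrise $\Omega_y$ by $\cX^{\rm sm}$ and by the hyperbolic metric. The $q$-expansion shows that the vertical part of $\operatorname{div}(dj)$ is $\operatorname{div}(p)$. At archimedean places $\|dj\|\gg\min(1,|j|,|j-1728|)$. Hence $\hdeg\Omega_y\leq O(h)$.

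We claim that the map to the $k$-th piece has height at most $O(k+e)+o(n)$. Two applications of Lemma \ref{lines} b) bound the supremum of $\|\sigma\mathfrak d\mathfrak d\|$ on $Y$ by the norm of $\sigma$ in $\mathcal T$, with total loss $o(n)$. At finite places we then apply Cauchy's inequality on a residue polydisc of $\cX^{\rm sm}\times\cX^{\rm sm}$. At archimedean places we lift to a product of discs of radius $1$ in $\mathbb H^2$. Since $\cP_t$ is flat in each variable, it does not change the mean of the logarithm on the boundary torus. The metric of $\mathcal O(e,e)$ changes it by $O(e)$. Finally, the coefficients of the leading form are at most $2^k$ times the Mahler measure. This proves the claim.

The last step of the filtration has degree at most $o(n^3)$. As $e\asymp na/N$, the slope inequality gives
$$\hdeg\mathcal H\leq\frac{\rho^2n^3}2\sum_W\Big(\dia{ty,y'}+O\big((a/N+\rho)h\big)\Big)+o(n^3).$$
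Compare this with \eqref{low} and let $n\to\infty$.
\end{proof}

\begin{prop}\label{upper}
We have $\lambda(t)=o(1)$.
\end{prop}
\begin{proof}
The $G$-translates of $D\times D$ form $|G|/|H|$ disjoint copies. Their pairs of class $c$ are spread equally over $p-1$ surfaces. We apply Proposition \ref{vojta} to $(W_c,a_c,\rho_c)$, and use \eqref{theta} and $|H|\ll ps$. The non-special pairs of class $c$ then contribute to $\dia{tD,D}$ an amount
$$\ll\frac{d^2}p\rho_ch+\frac{|H|}{p^3}\cdot\frac{a_c\nu_c}{\rho_c^2}\ll dh\,p^{-\eta/2}\theta(c)+p^{2-\eta}.$$
The sum over $c$ is $o(dh)$, by \eqref{theta} and Lemma \ref{height}.

For a special pair, let $W$ be its $\SL_2(\F_p)$-orbit, and put $a=a_c+p^2$ and $\rho=a/N$. The $N$ points of $W$ lie on distinct fibres, so $a\mathbf F-\rho\mathbf E_W$ is nef. Proposition \ref{vojta} gives
$$\dia{ty,y'}\ll h(1+\theta(c))/p+p\theta(c).$$
By Lemma \ref{trees}, each $y\in D$ has $O^*(s)$ special partners, with $O^*(1)$ in each class. Together they contribute $O^*\big(h(s+p^{\eta/5})/p+p^{1+\eta/5}\big)$. This is $o(h)$ by Lemmas \ref{height} and \ref{local}.
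\end{proof}

\section{Proofs of the Main Results}

\subsection{Full torsion}
\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that for each $\eta$ the point $x$ cannot exist when $p$ is large. Consider
$$B_1=B_0-\tfrac32\mathbf L+\tfrac12\Theta_0 .$$
For $1<m\in\cN$ we have $\tau(m)/\psi(m)\geq3/(2m)$. So $B_1\geq0$ by \eqref{hecke}. Its diamond operators have total coefficient $o(1)$, and Lemma \ref{trees} then gives $\kappa(B_1)=o(1)$. Since $m(B_1)\lessapprox p^2$, Proposition \ref{pos} gives $\lambda(B_1)\leq o(1)$.

Now $\lambda(\mathbf L)=o(1)$ by \eqref{first}, and $\lambda(B_0)=o(1)$ by Propositions \ref{decomp} and \ref{upper}. Hence $\lambda(\Theta_0)\leq o(1)$. But $m(\Theta_0-1)=o(1)$, so $\lambda(\Theta_0)\sim\lambda(1)$, and $\lambda(1)\gg1$ by Proposition \ref{lower}. This is a contradiction.

For the upper bound, the mod $p$ image of a fixed CM curve over $\Q$ lies in the normaliser of a Cartan subgroup once $p$ is large. So it has order less than $2p^2$.
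\end{proof}

\subsection{Galois images and cyclotomic division fields}
\begin{proof}[Proof of Theorems \ref{image} and \ref{cyclo}]
Apply Theorem \ref{main} over $K(E[p])$. Its degree over $K$ is the order of the mod $p$ image, which is at most $p-1$ in Theorem \ref{cyclo}.

The CM example above shows that Theorem \ref{image} is optimal. For Theorem \ref{cyclo}, let $p=\mathfrak p\overline{\mathfrak p}$ split in the CM field $k$ of that curve. The field $K=k(E[\mathfrak p])$ has degree at most $2(p-1)$, and $E[p]\simeq\Z/p\Z\times\mu_p$ over $K$.
\end{proof}

\section{Limits of the method and future work}\label{sec:limits}

\subsection{Obstacles to pushing further}
We do not answer the question of Hindry and Silverman in full. For that one would need $d(X_1(p))=p^{1+o(1)}$, and the main obstacle is Proposition \ref{lower}. With a single point of order $p$, the graph $\Lambda$ has only $p$ elements. The determinant then gives $\dia{y,y'}\geq-O(h/\sqrt p)$, which is too weak once $d$ exceeds $\sqrt p$.

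The constant $c_\epsilon$ is not explicit. In particular, for CM forms the lower bound for $L(\operatorname{ad}f,1)$ that we use rests on Siegel's theorem.

\subsection{Future work}
It is natural to expect the same exponent at composite level. There, matrices that are scalar modulo a proper divisor of the level produce further main terms in Lemmas \ref{fix} and \ref{rtf}, and we have not treated these. It would also be interesting to know whether the points of least degree on $X(p)$ are CM points for all large $p$.

\section{Summary of results}
The table gives, for each condition, bounds for the least degree of a field $K$ over which some elliptic curve satisfies it, with $p$ large. LB and UB stand for the lower and upper bound. The upper bound in the second row is for $p\equiv1\pmod3$. For comparison, each component of $X(p)$ has gonality $\asymp p^3$.

\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
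Condition & LB & Reference & UB\\\hline
$E[p]\subseteq E(K)$ & $c_\epsilon p^{2-\epsilon}$ & Theorem \ref{main} & $2p^2$\\
$K(E[p])=K(\zeta_p)$ & $c_\epsilon p^{1-\epsilon}$ & Theorem \ref{cyclo} & $2p$\\\hline
\end{tabular}
\end{center}

\end{document}
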